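\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{openproblem}{Open Problem}
\newenvironment{claimproof}{\begin{proof}\renewcommand{\qedsymbol}{$\lrcorner$}}{\end{proof}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\seg}{\operatorname{seg}}
\newcommand{\eps}{\varepsilon}
\newcommand{\problem}[3]{\par\medskip\noindent\fbox{\parbox{0.97\textwidth}{\textsc{#1}\\
\textbf{Input:} #2\\ \textbf{Task:} #3}}\par\medskip}

\title{Minimum Fill-In and Weighted Scheduling with Precedence Constraints in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

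\begin{document}
\maketitle

\begin{abstract}
The \textsc{Minimum Fill-In} problem asks for the fewest edges whose addition makes a graph chordal. Fomin and Villanger [STACS 2010] solved it in time $O(1.7347^n)$. We give a deterministic algorithm that runs in time $2^{o(n)}$ on all $n$-vertex graphs. It builds on a second result: the scheduling problem $1|\mathrm{prec}|\sum w_jC_j$ on $n$ jobs can be solved in time $2^{o(n)}$ whenever the lengths and weights have $o(n)$ bits. Both algorithms use an identity from the recent refutation of the Exponential Time Hypothesis. We apply it to networks whose nodes have very different sizes, and we use Sidney's decomposition to describe an optimal order by such a network. The bound on the numbers cannot be dropped unless \textsc{Subset Sum} has a subexponential algorithm, even if the precedence graph is a tree.
\end{abstract}

\section{Introduction}

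In October 2026, two preprints showed that \textsc{3-SAT} on $n$ variables can be solved in time $2^{o(n)}$, refuting the Exponential Time Hypothesis (ETH) \cite{Cla26,Ope26}. Subexponential algorithms followed for many graph problems \cite{Gas26,KPS26}, including \textsc{Hamiltonicity} \cite{KKN26}. Problems that ask for an optimal \emph{ordering} do not inherit such a bound directly. An ordering takes about $n\log n$ bits to write down, while the new algorithms save only a factor of about $\sqrt{\log n}$ in the exponent. We study two classical problems of this kind.

The first comes from sparse Gaussian elimination and was shown to be NP-hard by Yannakakis \cite{Yan81}.

\problem{Minimum Fill-In}{A graph $G$ on $n$ vertices.}{Add as few edges as possible to make $G$ chordal.}

Dynamic programming over vertex subsets solves it in time $2^nn^{O(1)}$ \cite{BFK12}. The use of potential maximal cliques lowered the base of the exponent \cite{FKTV08}, eventually to $1.7347$ \cite{FV10}. Bliznets et al.\ excluded time $2^{o(n)}$ under a hypothesis on approximating \textsc{Min Bisection} \cite{BCK16}, and Cao and Sandeep excluded time $2^{O(n^{1-\delta})}$ under ETH \cite{CS20}. Our main result is the following; its proof is in Section~\ref{sec:fill}.

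\begin{theorem}\label{thm:fill}
For every $\eps>0$, \textsc{Minimum Fill-In} can be solved deterministically in time $O_\eps(2^{\eps n})$.
\end{theorem}

The proof relies on an algorithm for the second problem, known as $1|\mathrm{prec}|\sum w_jC_j$.

\problem{Weighted Scheduling}{$n$ jobs with integer lengths $p_v$ and weights $w_v$ in $[0,W]$, and a partial order on the jobs.}{Process the jobs on one machine, respecting the partial order, so as to minimize $\sum_v w_vC_v$, where $C_v$ is the completion time of $v$.}

This problem is strongly NP-hard \cite{Law78}. Woeginger asked whether the $2^n$ time dynamic program for scheduling under precedence constraints can be beaten \cite{Woe08}, and Cygan et al.\ did so for unit weights, with a base slightly below two \cite{CPPW14}. We solve the weighted problem in time $O_\eps(2^{\eps n}W^{c})$ for every $\eps>0$, where $c$ depends on $\eps$ (Theorem~\ref{thm:sched}). All constants are computable from $\eps$. Interleaving the algorithms for $\eps=1/2,1/4,\dots$ therefore gives time $2^{o(n)}$ for \textsc{Minimum Fill-In}, and also for \textsc{Weighted Scheduling} when $\log W=o(n)$. For longer numbers we obtain no improvement, and we show that a subexponential algorithm would imply one for \textsc{Subset Sum} (Theorem~\ref{thm:lower}).

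To see the difficulty, cut an optimal schedule into $q$ intervals. Once its jobs are known, each interval can be solved in time about $2^{n/q}$. One may try to search through all such partitions with a tensor network that has a node for each interval. Telling the nodes their jobs takes $n\log q$ wires, however, and on a network with $q$ large nodes the best bound in \cite[Theorem 27]{Gas26} saves only a factor $\sqrt{\log q}$.

We get around this in two steps. First, by a theorem of Sidney \cite{Sid75}, each interval splits into connected sets, ordered by their ratio of weight to length. After a sparsification, a large connected set can be named with few bits per job. A small one still needs $\log q$ bits to name its interval, but its ratio assigns it for free to one of a great many tiny nodes. Second, we show that wires between tiny nodes remain cheap when the network also contains large nodes. For \textsc{Minimum Fill-In}, the top of an optimal elimination tree consists of a few paths, and ordering each path is a scheduling problem.

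From the work on ETH we need one algebraic identity (Lemma~\ref{lem:cross}), which originates in \cite{Cla26} and which we quote from Gaspers \cite{Gas26}. The way we apply it in Lemma~\ref{lem:step} follows his Lemmas 10 and 11. Our sparsification is in the spirit of the container method of Kleitman and Winston \cite{KW82}, which Koana, Kumabe and Nederlof used for \textsc{Set Cover} and \textsc{Hamiltonicity} \cite{KKN26}. Two further recent preprints give subexponential algorithms for ordering and acyclicity problems \cite{Cnt26,Ord26}; we have not been able to compare our results with their full texts.

Section~\ref{sec:prel} fixes notation and collects known tools. The algorithms are in Section~\ref{sec:upper}, the reduction from \textsc{Subset Sum} is in Section~\ref{sec:lower}, and Section~\ref{sec:conc} closes with an open problem.

\section{Preliminaries}\label{sec:prel}

Logarithms are binary and $[a]=\{1,\dots,a\}$. A function on elements is extended to sets by summation. Constants hidden by $O(\cdot)$ are absolute unless a subscript says otherwise. We always assume that the instance is large compared with the fixed parameters, since smaller instances can be solved by the $2^n$ time algorithms.

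\subsection{Graphs and Schedules}

For $X\subseteq V(G)$, let $N(X)$ be the set of vertices outside $X$ that have a neighbor in $X$. An \emph{elimination forest} of $G$ is a rooted forest $T$ on $V(G)$ in which every edge of $G$ joins a vertex to one of its ancestors. Let $T_v$ consist of $v$ and its descendants. Then $N(T_v)$ contains only proper ancestors of $v$. The \emph{cost} of $T$ is $\sum_v|N(T_v)|$. The next fact is standard.

\begin{lemma}\label{lem:forest}
The minimum cost of an elimination forest equals the minimum number of edges of a chordal supergraph of $G$. It is attained by a forest in which every $G[T_v]$ is connected.
\end{lemma}
\begin{proof}
Given $T$, join each $v$ to all of $N(T_v)$. This yields a supergraph of $G$ whose number of edges is the cost of $T$. If $a,b\in N(T_v)$ and $a$ is below $b$, then $b\in N(T_a)$. So any bottom-up order is a perfect elimination order.

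Conversely, take a perfect elimination order of a chordal supergraph. Let $T_v$ be the component of $v$ in the subgraph of $G$ induced by $v$ and all earlier vertices. These sets define an elimination forest. Each $u\in N(T_v)$ is later than $v$ and is joined to $v$ by a path through earlier vertices. Hence $uv$ is an edge of the supergraph \cite{RTL76}.
\end{proof}

For $U\subseteq V(G)$, let $f(U)$ be the minimum of $\sum_{v\in U}|N(T_v)|$ over the elimination forests of $G[U]$ with connected subtrees, where neighborhoods are taken in $G$. The function $f$ is additive over components, and $f(U)=|N(U)|+\min_{v\in U}f(U\setminus\{v\})$ for connected $U$. So it can be computed in time $2^{|U|}n^{O(1)}$.

We give precedence constraints by a digraph $D$ on the jobs, and we allow cycles. A \emph{schedule} of a job set $U$ is an order of the strong components of $D[U]$ in which no arc points backwards. The completion time of a job is the total length of its own component and all earlier ones. Let $\opt(U)$ be the least possible value of $\sum_{v\in U}w_vC_v$. It can be computed by dynamic programming in time $2^{|U|}$, up to a polynomial factor. If $B_1,\dots,B_t$ is an ordered partition of $U$ with no backward arc, then the best schedule that processes the parts in this order has cost
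\begin{equation}\label{eq:split}
\sum_i\opt(B_i)+\sum_{i<j}p(B_i)\,w(B_j).
\end{equation}
A job is \emph{null} if its length and weight are zero. We need Sidney's decomposition \cite{Sid75} in a form without ties.

\begin{lemma}\label{lem:sidney}
Given $N\ge2$ jobs, we can compute in polynomial time positive integers $p'_v,w'_v$ such that the ratio $\rho(A)=w'(A)/p'(A)$ has the following properties.
\begin{enumerate}
\item[(i)] Disjoint nonempty sets have different ratios.
\item[(ii)] Every job set $U$ has a schedule, optimal for $p$ and $w$, that is a concatenation of sets $A_1,\dots,A_t$ with each $D[A_i]$ weakly connected and $\rho(A_1)>\dots>\rho(A_t)$. We call these sets \emph{atoms}.
\end{enumerate}
\end{lemma}
\begin{proof}
Number the jobs by $[N]$ and assume $W\ge1$. Put $\zeta_v=(2N)^v$, $M=4N^2W\zeta_N$, $p'_v=Mp_v+1$ and $w'_v=Mw_v+\zeta_v$. If $\rho(A)=\rho(B)$, then reducing $w'(A)p'(B)=w'(B)p'(A)$ modulo $M$ gives $\zeta(A)|B|=\zeta(B)|A|$. For disjoint sets this is impossible, because the term of the highest job in $A\cup B$ exceeds the whole other side. This proves (i).

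The new cost of a schedule is $M^2$ times its old cost plus an error in $[0,M^2)$. So it suffices to find a schedule that is optimal for $p',w'$. Contract the strong components of $D[U]$, and call a set \emph{initial} if no arc enters it. Let $A_1$ be inclusion-minimal among the nonempty initial sets of maximum ratio. It is weakly connected, since otherwise one of its components would do.

Subtract $\rho(A_1)p'_v$ from every weight. This changes the costs of all schedules by the same amount, and now $w'(A_1)=0\ge w'(I)$ for every initial set $I$. The cost of a schedule is $\sum_vp'_v(w'(U)-w'(I_v))$, where $I_v$ is the set of jobs before $v$. Moving $A_1$ to the front replaces each $I_v$ by $I_v\cap A_1$ or $I_v\cup A_1$. The weights of these two initial sets are nonpositive and add up to $w'(I_v)$, so both are at least $w'(I_v)$. Hence some optimal schedule starts with $A_1$. Continue with $U\setminus A_1$. As $A_1\cup A_2$ is initial, the original ratios satisfy $\rho(A_2)\le\rho(A_1)$, and the inequality is strict by (i).
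\end{proof}

\subsection{Networks and Formulas}

A \emph{network} is a loopless multigraph in which each node $v$ has a table $t_v\colon\{0,1\}^{E(v)}\to\mathbb Z[y]$, indexed by the assignments to its incident edges. Its \emph{value} is $\sum_{x\in\{0,1\}^E}\prod_vt_v(x|_{E(v)})$. We can \emph{merge} a set of nodes into one by summing over the edges inside the set. This preserves the value and takes time exponential in the number of edges incident with the set. For a node set $A$, an edge is \emph{inner} if both its ends are in $A$, and \emph{outer} if exactly one is.

\begin{lemma}[{\cite[Lemma 8]{Gas26}}]\label{lem:cross}
For every $\lambda\ge1$ there are functions $\chi_{\rm row},\chi_{\rm col}$ of $x_1,x_2,x_3,x_4\in\{0,1\}^\lambda$ with
\[
\mathbf 1[x_1=x_4]\,\mathbf 1[x_2=x_3]=\chi_{\rm row}+\chi_{\rm col}.
\]
Here $\chi_{\rm row}$ is a sum of at most $12^{\lambda/2}$ products $\alpha(x_1,x_2)\alpha'(x_3,x_4)$, and $\chi_{\rm col}$ is a sum of at most $12^{\lambda/2}$ products $\alpha(x_1,x_3)\alpha'(x_2,x_4)$. All these functions are integer-valued. Each can be evaluated, and each product listed, in time polynomial in $\lambda$.
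\end{lemma}

\begin{lemma}[Sparsification lemma \cite{CIP06,IPZ01}]\label{lem:ipz}
Fix $k$ and $\gamma>0$. Given a $k$-CNF formula on $N$ variables, one can compute in time $2^{\gamma N}N^{O_k(1)}$ at most $2^{\gamma N}$ $k$-CNF formulas whose disjunction is equivalent to it and in which every variable occurs $O_{k,\gamma}(1)$ times.
\end{lemma}

\section{Upper Bounds}\label{sec:upper}

Section~\ref{sec:net} turns Lemma~\ref{lem:cross} into an algorithm for a general optimization problem, and Section~\ref{sec:tiles} provides short descriptions of connected sets. We combine the two for \textsc{Weighted Scheduling} in Section~\ref{sec:sched} and for \textsc{Minimum Fill-In} in Section~\ref{sec:fill}.

\subsection{Networks with Nodes of Different Sizes}\label{sec:net}

We first reduce the number of edges inside a set of small nodes without touching the remaining nodes. Running times in the next two lemmas count ring operations.

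\begin{lemma}\label{lem:step}
There is an absolute constant $c\ge1$ with the following property. Let $g\ge2$ be an integer and $\Lambda\ge g^{12}$. Let $A$ be a set of nodes of degree at most $\Lambda/g^{12}$, with at most $L\le\Lambda$ inner edges and at most $\Lambda$ outer edges. Then the value of the network is the sum of the values of at most $2^{g^4}$ networks,each obtained by replacing $A$ with $g$ nodes that inherit its outer edges. These nodes have degree at most $c\Lambda/g$ and at most $0.95L+c\Lambda/g$ inner edges. The networks can be computed in time $O_g(2^{O(\Lambda/g)})$, up to a polynomial factor.
\end{lemma}
\begin{proof}
The degrees in $A$ add up to at most $3\Lambda$. By merging greedily, we may assume that $A$ has $O(g^{12})$ nodes, of degree at most $B=2\Lambda/g^{12}$.

Map the nodes of $A$ independently and uniformly to the grid $[g]\times[g]$. Let $Y_{ab}$ be the number of edges between the distinct grid points $a$ and $b$, and let $Y_a$ be the sum of the degrees at $a$. Then $\mathbb E Y_{ab}\le2L/g^4$ and $\mathbb EY_a\le3\Lambda/g^2$. Each edge shares an end with at most $2B$ edges, so $\operatorname{Var}Y_{ab}\le2B\,\mathbb EY_{ab}$, and these variances add up to at most $2B\Lambda$. The variances of the $Y_a$ add up to at most $\sum_{v\in A}\deg(v)^2\le3B\Lambda$. Hence for some map all these variables are within $\sqrt{5B\Lambda}\le4\Lambda/g^6$ of their expectations. We find such a map by trying all of them, and merge the nodes at each grid point. After adding edges that are forced to be zero, any two points share exactly $\lambda=\lceil2L/g^4+4\Lambda/g^6\rceil$ edges, and each point has degree $O(\Lambda/g^2)$.

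For $i<i'$ and $j<j'$, consider the rectangle with corners $(i,j),(i,j'),(i',j),(i',j')$. Cut the $\lambda$ edges on each of its two diagonals. Connect the four bundles of loose ends, in this order of the corners, to a new node with table $\mathbf 1[x_1=x_4]\mathbf 1[x_2=x_3]$. Doing so for all $\binom g2^2$ rectangles preserves the value. By Lemma~\ref{lem:cross} and linearity, the value is a sum over all ways to choose $\chi_{\rm row}$ or $\chi_{\rm col}$ at each new node.

Fix such a choice. By symmetry, assume that at least half of the rectangles have $\chi_{\rm row}$. Split each of their nodes into a node in row $i$ and a node in row $i'$, joined by at most $1.8\lambda+1$ edges that carry the index of the product. Put the node of every other rectangle in row $i'$, so that $2\lambda$ of its edges go to row $i$. Now merge each row. Counting also the edges within columns, the number of edges between rows is at most
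\[
\tfrac{g^4}{4}(1.9\lambda+1)+g^3\lambda\le0.95L+O(\Lambda/g).
\]
Before merging, each row is incident with $O(\Lambda/g)$ edges. This bounds both its degree and the logarithm of the time needed for its table.
\end{proof}

From now on, $\eps>0$ is smaller than a suitable absolute constant.

\begin{definition}
A sequence $(C_1,h_1),\dots,(C_k,h_k)$ with $1\le C_1\le\dots\le C_k$ is \emph{$\eps$-admissible} if, with $h_0=1/\eps$, we have $\log h_i\ge(C_i\log h_{i-1}/\eps)^{53}$ for all $i\in[k]$.
\end{definition}

\begin{lemma}\label{lem:layers}
Fix an $\eps$-admissible sequence. Suppose that the nodes of a network are partitioned into layers $A_1,\dots,A_k$. Suppose that for all $i$, the nodes of $A_i$ have degree at most $n/h_i$ and the degrees in $A_1\cup\dots\cup A_i$ add up to at most $3C_in$. Then the value can be computed in time $2^{O(\eps n)}$, up to a factor polynomial in the number of nodes.
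\end{lemma}
\begin{proof}
We work in rounds $i=k,\dots,1$. Round $i$ takes the set $A$ that consists of $A_i$ and the nodes produced in round $i+1$. It replaces $A$ by nodes of degree at most $n/h_{i-1}$ with at most $\eps n$ inner edges, and it branches into a constant number of networks. After round $1$ each network has at most $\eps n$ edges, and we evaluate it by brute force.

At the start of round $i$, the nodes of $A$ have degree at most $n/h_i$, and at most $\Lambda=4C_in$ edges are incident with $A$. Let $g=\lceil16cC_ih_{i-1}\rceil$, $x=8C_i/\eps$, $t=14\lceil\log x\rceil$ and $g_j=g^{13^j}$. Since $13^{14}<2^{52}$, we have $\log g_t\le(2x)^{52}\log g\le\log h_i$ by admissibility. So the degrees in $A$ are at most $\Lambda/g_t$.

Apply Lemma~\ref{lem:step} with $g_{t-1},\dots,g_0$ in turn. This is possible because $c\Lambda/g_j\le\Lambda/g_{j-1}^{12}$, and because $g\ge20c$ keeps the number of inner edges at most $\Lambda$. The final degrees are at most $c\Lambda/g\le n/h_{i-1}$. As $0.95^{14}<1/2$, at most $\Lambda/x+2c\Lambda/g\le\eps n$ inner edges remain. Each step takes time $2^{O(\Lambda/g)}=2^{O(\eps n)}$.
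\end{proof}

We use this lemma only through the following optimization problem.

\begin{definition}
A \emph{system} consists of a CNF formula, an additive constant, and disjoint sets of variables called \emph{stations}. Each variable $x$ in a station has a positive integer \emph{price} $\pi(x)$ and \emph{mass} $2^{-\pi(x)}$. Each station $\Sigma$ has a function $\phi_\Sigma\colon2^\Sigma\to\mathbb N\cup\{\infty\}$. A \emph{solution} is the set $X$ of true variables of a satisfying assignment. Its \emph{cost} is the additive constant plus $\sum_\Sigma\phi_\Sigma(X\cap\Sigma)$.
\end{definition}

\begin{proposition}\label{prop:system}
Fix an $\eps$-admissible sequence and an integer $\nu$. Consider a system with at most $\nu n$ variables and $\nu$ stations, whose clause sizes and prices are at most $\nu$. Assume that the finite values of $\phi_\Sigma$ are at most $M$ and that $\phi_\Sigma(Y)$ can be computed in time $2^{O(\pi(Y))}(n+M)^{O(1)}$. Let the stations be divided into layers $1,\dots,k$ such that layers $1,\dots,i$ have total mass at most $C_in$. Call a solution $X$ \emph{cheap} if, for all $i$,
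\begin{itemize}
\item the variables of $X$ in layers $1,\dots,i$ have total price at most $C_in$, and
\item $\pi(X\cap\Sigma)\le n/h_i^2$ for every station $\Sigma$ in layer $i$.
\end{itemize}
If some cheap solution has finite cost, then in time $2^{O(\eps n)}M^{O(1)}$ we can find a solution that costs no more than any cheap solution.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:ipz}, at the expense of a factor $2^{\eps n}$ we may assume that each variable occurs in a bounded number of clauses. Let $h$ be a large constant. Split the stations into a constant number of \emph{groups}, each with at most $n/(2h)$ variables. For each group $\Gamma$, guess the price $b_\Gamma$ of $X\cap\Gamma$, subject to the inequalities that define cheapness. There are polynomially many guesses.

Let $\mathcal A_\Gamma$ be the family of subsets of $\Gamma$ of price at most $b_\Gamma$, and let $m_\Gamma$ be the mass of $\Gamma$. For $0<\theta\le1$,
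\begin{equation}\label{eq:kraft}
|\mathcal A_\Gamma|\,(\theta/2)^{b_\Gamma}\le\prod_{x\in\Gamma}\bigl(1+(\theta/2)^{\pi(x)}\bigr)\le e^{\theta m_\Gamma}.
\end{equation}

Build a network with a node for every variable, clause, group and station. A variable node is joined to its clauses and to its group, if it has one, and forces these edges to be equal. A clause node checks its clause. A group node checks that its true variables form a member of $\mathcal A_\Gamma$, and sends the index of this member to its station over $\lceil\log|\mathcal A_\Gamma|\rceil$ edges. A station node decodes the indices into a set $Y$ and takes the value $y^{\phi_\Sigma(Y)}$. Its value is $0$ if $\phi_\Sigma(Y)=\infty$ or an index is invalid. The value of the network is thus the generating function, by cost, of the solutions that respect the guess.

By \eqref{eq:kraft} with $\theta=1$, the degrees of the stations in layers $1,\dots,i$ add up to at most $(1+\log e)C_in+O_{\nu,h}(1)\le3C_in$. By \eqref{eq:kraft} with $\theta=h_i^{-2}$, a station in layer $i$ has degree at most
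\[
(1+2\log h_i+2C_i)\,n/h_i^2+O_{\nu,h}(1)\le n/h_i.
\]
All other nodes form layer $k+1$. Their degrees are at most $n/h$, and the sum of all degrees is at most $C_{k+1}n$ for a constant $C_{k+1}\ge C_k$ that does not depend on $h$. So we can choose $h_{k+1}=h$ to keep the sequence admissible, and apply Lemma~\ref{lem:layers}.

All polynomials that arise have degree at most $\nu M$ and coefficients with polynomially many bits. The least exponent over all guesses gives the desired cost. We recover a solution by fixing the variables one at a time.
\end{proof}

\subsection{Short Descriptions of Connected Sets}\label{sec:tiles}

Let $D$ be a digraph on a set $V$ of $N$ vertices, and let $Q\ge4$ be a constant. A \emph{labeling} is a map $\beta\colon U\to[Q]$, for some $U\subseteq V$, such that $\beta(u)\le\beta(v)$ for every arc $(u,v)$ of $D[U]$. A \emph{hint} is a triple $(H,\ell,r)$ of a graph $H$ on $V$ and two integer-valued functions on $V$. It \emph{fits} $\beta$ if every arc $(u,v)$ of $D[U]$ with $\beta(u)=\beta(v)$ either is an edge of $H$ or satisfies $\beta(u)=r(u)$ and $\beta(v)=\ell(v)$. It is important below that the degree of $H$ can be made polylogarithmic in $Q$.

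\begin{lemma}\label{lem:hints}
In time $2^{O(N/\log Q)}$ we can list hints whose graphs have maximum degree at most $\Delta=14\lceil\log Q\rceil^6$, such that every labeling is fitted by one of them.
\end{lemma}
\begin{proof}
Fix $\beta$ and let $a=\lceil\log Q\rceil^{-2}$. On $U$ put $\beta^-=\beta^+=\beta$, and outside $U$ put $\beta^-=0$ and $\beta^+=Q+1$. Then $\beta^-(u)\le\beta^+(v)$ for all arcs $(u,v)$. We construct $\ell\le\beta^+$ and $r\ge\beta^-$, and let $H$ consist of the arcs $(u,v)$ with $r(u)>\ell(v)$. This hint fits: any other arc within $U$ has $\beta(u)\le r(u)\le\ell(v)\le\beta(v)$. Below, an empty maximum is $0$ and an empty minimum is $Q+1$.

Sample a set $F_1\subseteq V$ at rate $a$. Let $\ell_1(v)$ be the maximum of $\beta^-$ over the in-neighbors of $v$ in $F_1$, and call an arc $(u,v)$ \emph{late} if $\beta^-(u)>\ell_1(v)$. If we scan the in-neighbors of $v$ by decreasing $\beta^-$, then all late arcs appear before the first sampled vertex. So $v$ has at most $1/a$ late incoming arcs in expectation. By Markov's inequality, we can fix $F_1$ with $|F_1|\le3aN$ and at most $3N/a$ late arcs.

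Next, sample $F_2$ at rate $a^2$, and let $F_3$ be the set of tails of late arcs with head in $F_2$. For $u\in F_3$ put $r_1(u)=\beta^-(u)$. For other $u$, let $r_1(u)$ be the minimum of $\ell_1$ over the out-neighbors of $u$ in $F_2$. Then $r_1\ge\beta^-$. Call $(u,v)$ \emph{active} if $r_1(u)>\ell_1(v)$. Active arcs with tail in $F_3$ are late. By scanning out-neighbors by increasing $\ell_1$, the expected number of other active arcs is at most $N/a^2$. So we can fix $F_2$ with $|F_2|\le4a^2N$, $|F_3|\le12aN$ and at most $7N/a^2$ active arcs.

Finally, let $F_4$ be the set of vertices on more than $\Delta=14/a^3$ active arcs. Then $|F_4|\le aN$. On $F_4$ put $\ell=\beta^+$ and $r=\beta^-$. For $v\notin F_4$, let $\ell(v)$ be the maximum of $\ell_1(v)$ and the values of $\beta^-$ on the in-neighbors of $v$ in $F_4$. Likewise, let $r(v)$ be the minimum of $r_1(v)$ and the values of $\beta^+$ on its out-neighbors in $F_4$. Every arc in $H$ is now active and avoids $F_4$, so $H$ has maximum degree at most $\Delta$.

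The hint is determined by $F_1,\dots,F_4$ and the values of $\beta^\pm$ on these at most $20aN$ vertices. There are $2^{O(aN\log(Q/a))}=2^{O(N/\log Q)}$ such descriptions. We try all of them and keep the hints of maximum degree at most $\Delta$.
\end{proof}

Fix a hint from this list, and put $R=\lceil\log Q\rceil$ and $\kappa=2\lceil\log\Delta\rceil+1=O(\log\log Q)$. A \emph{piece} is a nonempty set of at most $2R\Delta$ vertices that is connected in $H$. A \emph{tile} is a pair $(P,z)$ of a piece and a label $z\in[Q]$. Suppose that for some integer $d\ge0$, each piece comes with at most $2^d$ \emph{predicted} labels. The \emph{price} of $(P,z)$ is $\kappa|P|$ plus the smallest surcharge that applies:
\begin{itemize}
\item $0$, if $z\in\{\ell(v),r(v)\}$ for some $v\in P$;
\item $d$, if $z$ is predicted for $P$;
\item $R$, always.
\end{itemize}

\begin{lemma}\label{lem:tiles}
Each vertex lies in $O_Q(1)$ tiles, and the total mass of all tiles is at most $4N$. Suppose that the hint fits $\beta$, that $D[A]$ is weakly connected, and that $\beta=z$ on $A$. Then $A$ can be partitioned into pieces whose tiles with label $z$ have total price at most $(\kappa+1)|A|$, unless $|A|<R$ and $A$ is itself a piece.
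\end{lemma}
\begin{proof}
A vertex lies in at most $\Delta^{2t}$ connected sets of size $t$. Hence $\sum_P|P|2^{-\kappa|P|}\le N$. The tiles of a piece $P$ have mass at most $(2|P|+2)2^{-\kappa|P|}$, which gives the bound $4N$.

Let $A'$ be a component of $H[A]$. If $|A'|\ge R$, root a spanning tree of $A'$ and repeatedly cut off a minimal subtree with at least $R$ vertices. Add the remainder to the last subtree. This gives pieces of size at least $R$, so each surcharge is at most the size of its piece. If $|A'|<R$ and $A'\ne A$, then some arc of $D[A]$ that is not an edge of $H$ has an end in $A'$. Since the hint fits, the surcharge of $(A',z)$ is $0$.
\end{proof}

\subsection{Weighted Scheduling}\label{sec:sched}

For later use, we allow several machines and let the set of jobs be variable. Each of $N$ jobs belongs to one of $\mu$ machines. Arcs of $D$ join jobs of the same machine, and all jobs on directed cycles are null. For a job set $U$, let $U_\sigma$ be its part on machine $\sigma$. We are given a target length for each machine, and we call $U$ \emph{valid} if every $p(U_\sigma)$ equals its target. Let $q\ge\mu$ be a large constant and $K=2^{\lceil\log q\rceil^{110}}$.

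\begin{proposition}\label{prop:sched}
We can list $2^{O(N/\log q)}(NW)^{O_q(1)}$ systems, each in polynomial time, with the following properties. Each has $O_q(N)$ variables and total mass at most $4N$. Its clause sizes, prices and number of stations are $O_q(1)$, and each station is called \emph{large} or \emph{small}. There is a variable $x_v$ for each job, and a solution \emph{selects} the jobs $v$ for which $x_v$ is true.
\begin{enumerate}
\item[(a)] Every solution of finite cost selects a valid set $U$ and has cost at least $\sum_\sigma\opt(U_\sigma)$.
\item[(b)] For every valid $U$, some system has a solution of cost $\sum_\sigma\opt(U_\sigma)$ that selects $U$ and has the following prices. In the large stations its price is $O(N\log\log q)$ in total and $O(N\log\log q/q)$ per station. In the small stations its price is $O(N\log q)$ in total and $O(N\log q/K)$ per station.
\end{enumerate}
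\end{proposition}
\begin{proof}
We use labels $z=(b,j)$, where $b\in[3q]$ is a \emph{block} and $j\in[2K+1]$ is a \emph{class}, ordered lexicographically. So $Q=3q(2K+1)$ and $\kappa=O(\log\log q)$. We build one system for each choice of the following data.
\begin{enumerate}
\item A hint from Lemma~\ref{lem:hints}.
\item For each block, its machine and whether it is \emph{null}. For each class, whether it is large or small.
\item For each label $z$, totals $p_z,w_z\in[0,NW]$. They must be zero in null blocks, and the lengths on each machine must add up to its target.
\item A division of the list of all pieces, sorted by decreasing $\rho$, into $2K+1$ consecutive and possibly empty parts. For a piece in part $j$ we predict all labels of class $j$, so $d=\lceil\log3q\rceil$.
\end{enumerate}
Besides the $x_v$, there is a variable for each tile $(P,(b,j))$ such that the jobs of $P$ belong to the machine of $b$ and are null if $b$ is null. The clauses say that the true tiles are disjoint and that $x_v$ is true exactly if a true tile contains $v$. They also forbid true tiles $(P,z)$ and $(P',z')$ with $z>z'$ and an arc from $P$ to $P'$. Let $B_z$ be the union of the true tiles with label $z$.

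The station of class $j$ consists of the tiles of class $j$ in non-null blocks, with their prices. Its function is $\sum_z\opt(B_z)$, summed over its labels, provided that $p(B_z)=p_z$ and $w(B_z)=w_z$ for each of them. Otherwise it is $\infty$. As the price of a tile is at least its size, this can be computed in the time required by Proposition~\ref{prop:system}. The additive constant is $\sum p_zw_{z'}$, summed over the pairs $z<z'$ on the same machine.

In a solution of finite cost, the sets $B_z$ form an ordered partition of the selected jobs with no backward arc. The sets in null blocks have $\opt(B_z)=0$. So (a) follows from \eqref{eq:split}.

For (b), take optimal schedules of the sets $U_\sigma$. Cut them greedily into maximal runs of strong components with at most $N/q$ jobs in total. A component with more than $N/q$ jobs forms a run of its own; its jobs are null, and we call the run null. Two consecutive runs on a machine have more than $N/q$ jobs, so there are at most $2q+\mu\le3q$ runs. These are the blocks. Reorder each non-null block according to Lemma~\ref{lem:sidney}. By \eqref{eq:split}, the schedules remain optimal.

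Now sort the atoms of all non-null blocks together by decreasing ratio. Cut this list greedily into maximal runs with at most $N/K$ jobs, which are the small classes. An atom with more than $N/K$ jobs forms a large class of its own. There are at most $2K+1$ classes. Label each job by its block and the class of its atom, using class $1$ in null blocks.

Ratios decrease within each block, so the labels are nondecreasing along each schedule. They therefore form a labeling, and the jobs with a given label form an interval of their schedule. Choose a hint that fits, together with the true data in items 2 and 3. Since all atoms have different ratios, we can choose the division in item 4 so that the label of every atom that is a piece is predicted for it.

Tile the null blocks by singletons and the atoms by Lemma~\ref{lem:tiles}. In the exceptional case of that lemma, use the atom itself as a piece, with surcharge at most $d$. This is a solution, and by \eqref{eq:split} it has the required cost. A large class is one atom, with more than $N/K\ge R$ and at most $N/q$ jobs, and it pays at most $\kappa+1$ per job. A small class has at most $N/K$ jobs and pays at most $\kappa+1+d=O(\log q)$ per job.
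\end{proof}

\begin{theorem}\label{thm:sched}
For every $\eps>0$ there is a constant $c$ such that \textsc{Weighted Scheduling} can be solved deterministically in time $O_\eps(2^{\eps n}W^c)$, where $W\ge1$ bounds the lengths and weights.
\end{theorem}
\begin{proof}
Apply Proposition~\ref{prop:sched} with one machine and $N=n$, and add the unit clauses $x_v$ for all jobs. Put the large stations in layer $1$ and the small ones in layer $2$. For a suitable absolute constant $c'$ and all large $q$, the solution in (b) is cheap for the sequence
\[
(c'\log\log q,\ q^{1/3}),\qquad(c'\log q,\ K^{1/3}).
\]
This sequence is $\eps$-admissible for large $q$, because $\log K\ge(\log q)^{110}$ and $110>2\cdot53$. We also take $\log q\ge1/\eps$. Apply Proposition~\ref{prop:system} to every system and keep the best solution. By (a) and (b), it yields an optimal schedule. The time is $2^{O(\eps n)}W^{O_q(1)}$, and rescaling $\eps$ finishes the proof.
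\end{proof}

A reduction of Lawler \cite{Law78} transfers this to \textsc{Optimal Linear Arrangement}, which asks for a bijection $\psi\colon V(G)\to[n]$ minimizing $\sum_{uv\in E(G)}\omega_{uv}|\psi(u)-\psi(v)|$.

\begin{corollary}
For every $\eps>0$, \textsc{Optimal Linear Arrangement} with $m$ edges and positive integer weights $\omega_{uv}\le W$ can be solved in time $O_\eps(2^{\eps(n+m)}W^{O_\eps(1)})$.
\end{corollary}
\begin{proof}
Give each vertex $v$ a job of length $1$ and weight $nW-\sum_u\omega_{uv}$. Give each edge $uv$ a job of length $0$ and weight $2\omega_{uv}$ that must follow $u$ and $v$. The best schedule with vertex order $\psi$ costs $nW\binom{n+1}2$ more than $\psi$ does.
\end{proof}

\subsection{Minimum Fill-In}\label{sec:fill}

We cut an elimination tree into a spine, which consists of a few paths, and small subtrees that hang from it. Each path becomes a machine. The hanging subtrees are collected in bins, each of which is evaluated by its own station.

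\begin{proof}[Proof of Theorem~\ref{thm:fill}]
We may assume that $G$ is connected. By Lemma~\ref{lem:forest}, it suffices to find an elimination forest of minimum cost. Let $s$ be a large constant. Guess a rooted tree with at most $2s$ nodes, called \emph{segments}, and a size $n_\sigma\in[n]$ for each segment $\sigma$.

A \emph{layout} assigns a segment $\seg(x)$ to each vertex $x$, and either puts $x$ in the \emph{spine} $S$ or puts it in one of $s^2$ \emph{bins}. Segment $\sigma$ must have $n_\sigma$ spine vertices. Moreover, the following must hold for each edge $ux$.
\begin{enumerate}
\item[(L1)] If $u,x\in S$, then one of $\seg(u),\seg(x)$ is equal to or above the other.
\item[(L2)] If $u\in S$ and $x\notin S$, then $\seg(u)$ is equal to or above $\seg(x)$.
\item[(L3)] If $u,x\notin S$, then they have the same segment and the same bin.
\end{enumerate}
Each segment $\sigma$ is a machine with target length $n_\sigma$. It has four jobs for each vertex $x$, and a layout selects them as follows.
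\begin{center}
\begin{tabular}{cccl}
job & length & weight & selected if and only if\\ \hline
$a_x$ & $1$ & $0$ & $x\in S$ and $\seg(x)=\sigma$\\
$b_x$ & $0$ & $0$ & $x\notin S$ and $\seg(x)=\sigma$\\
$c_x$ & $0$ & $0$ & $\seg(x)$ is strictly below $\sigma$\\
$e_x$ & $0$ & $1$ & $x\in S$ and $\seg(x)$ is equal to or above $\sigma$
\end{tabular}
\end{center}
On each machine there are arcs $a_x\to e_x$ and $a_x\to c_u$ for all vertices $x,u$. For each ordered pair of adjacent vertices $x,u$, there are also arcs
\[
a_x\to b_u,\qquad b_x\to b_u,\qquad a_x\to e_u,\qquad b_x\to e_u,\qquad c_x\to e_u.
\]
Only $b$-jobs lie on cycles, and there are $N\le8sn$ jobs in all. If a layout selects the job set $U$ and has bins $V_1,\dots,V_{s^2}$, then its \emph{value} is
\[
\sum_\sigma\Bigl(\opt(U_\sigma)-\binom{n_\sigma+1}2\Bigr)+\sum_if(V_i).
\]

\begin{claim}\label{cl:sound}
From a layout we can construct an elimination forest whose cost equals the value of the layout.
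\end{claim}
\begin{claimproof}
Take optimal schedules. Arrange the spine vertices of each segment in a path, from top to bottom in the order of their $a$-jobs. Attach its top to the bottom of the path of the parent segment. By (L3), each component $Z$ of $G-S$ lies in one segment $\sigma$. Its $b$-jobs form a strong component and have a common completion time $t$. Attach a tree that attains $f(Z)$ below the $t$-th vertex of $\sigma$. If $t=0$, attach it below the bottom of the parent segment instead, or leave it as a separate tree if $\sigma$ is the root. By (L1), (L2) and the arcs $a_x\to b_u$, the result $T$ is an elimination forest. By (L3), the vertices outside $S$ contribute $\sum_if(V_i)$ to its cost.

Let $v$ be the $t$-th vertex of $\sigma$. Then $x\in T_v$ if and only if one of $a_x,b_x,c_x$ is selected on $\sigma$ and completes at time at least $t$. Every $u\in N(T_v)$ is an ancestor of $v$, so $e_u$ is selected on $\sigma$. Let $m_u$ be the latest completion time of a selected in-neighbor of $e_u$, or $0$ if there is none. The number of spine vertices $v$ of $\sigma$ with $u\in N(T_v)$ is $m_u$ if $\seg(u)$ is strictly above $\sigma$. It is $m_u-C_{a_u}$ if $\seg(u)=\sigma$. Hence the spine vertices of $\sigma$ contribute
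\begin{equation}\label{eq:seg}
\sum_um_u-\binom{n_\sigma+1}2.
\end{equation}
In an optimal schedule each $e_u$ completes at time $m_u$, so $\sum_um_u=\opt(U_\sigma)$.
\end{claimproof}

Let $R_0=\lceil\log s^2\rceil$. Order the vertices arbitrarily and split them into $sR_0$ consecutive \emph{ranges} of size at most $\lceil n/(sR_0)\rceil$. The \emph{home} of a vertex set is the number of the range that contains its first vertex.

\begin{claim}\label{cl:complete}
For some guess there is a layout whose value is at most the minimum cost of an elimination forest, in which every bin has at most $2n/s$ vertices and every component of $G-S$ with fewer than $R_0$ vertices lies in the bin numbered by its home.
\end{claim}
\begin{claimproof}
Let $T$ be an optimal elimination tree with connected subtrees, and let $S=\{v:|T_v|>n/s\}$. This is a subtree that contains the root and has fewer than $s$ leaves. Cutting it below each branching vertex gives fewer than $2s$ paths, which are the segments. The components of $G-S$ are the maximal subtrees of $T$ outside $S$. Each has at most $n/s$ vertices, and we assign it to the segment of its parent.

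Put each component with fewer than $R_0$ vertices in the bin of its home. These $sR_0$ bins have at most $2n/s$ vertices each. Pack the other components greedily into at most $s+1$ further bins of that capacity. For large $s$, at most $s^2$ bins are used, and (L1)--(L3) hold.

On each machine, schedule the $a$-jobs from top to bottom. Put the $b$-jobs of each component directly after the $a$-job of its parent, the $c$-jobs after all $a$-jobs, and each $e$-job as early as possible. The description of $T_v$ in the previous proof applies again. So the spine vertices of $\sigma$ contribute \eqref{eq:seg}, which is at least $\opt(U_\sigma)-\binom{n_\sigma+1}2$. The other vertices contribute at least $\sum_if(V_i)$.
\end{claimproof}

It remains to find a layout of at most this value. Take a system from Proposition~\ref{prop:sched} for the jobs above, with $q$ large compared with $s$. Add a variable for each vertex and each possible combination of a segment with the spine or a bin. Add clauses which say that each vertex has exactly one combination, that (L1)--(L3) hold, and that jobs are selected according to the table. These clauses have size $O_s(1)$.

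To evaluate the bins, view $G$ as a digraph with both arcs for each edge. By (L3), the assignment of bins to $V(G)\setminus S$ is a labeling with $Q=s^2$. Try every hint from Lemma~\ref{lem:hints}. Predict for each piece its home, so that $d=0$, and add a variable for each tile. Add clauses which say that $x$ lies in bin $i$ exactly if some true tile with label $i$ contains $x$. The tiles with label $i$ form a new station, whose function is $f$ of the union of its true tiles. Subtract $\sum_\sigma\binom{n_\sigma+1}2$ from the additive constant.

By Proposition~\ref{prop:sched}(a), each solution of finite cost describes a layout and costs at least its value. Conversely, consider the layout of Claim~\ref{cl:complete} and a hint that fits its bins. Tile each component of $G-S$ by Lemma~\ref{lem:tiles}. In the exceptional case the component is a piece and its bin is predicted. So the bins pay $O(\log\log s)$ per vertex. Together with Proposition~\ref{prop:sched}(b), we obtain a solution whose cost is the value of this layout.

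Put the bin stations in layer $1$, the large stations in layer $2$ and the small stations in layer $3$. For an absolute constant $c'$, the mass bounds hold and this solution is cheap for the sequence
\[
(c'\log\log s,\ s^{1/3}),\qquad(c's\log\log q,\ q^{1/3}),\qquad(c's\log q,\ K^{1/3}).
\]
The sequence is $\eps$-admissible if we first choose $s$ large in terms of $\eps$, and then $q$ large in terms of $s$. With such a choice there are
\[
2^{O(n/\log s+sn/\log q)}\,n^{O_q(1)}=2^{O(\eps n)}
\]
systems. We apply Proposition~\ref{prop:system} to each and keep the best solution. By Claims~\ref{cl:sound} and~\ref{cl:complete}, it yields an optimal elimination forest. Rescaling $\eps$ completes the proof.
\end{proof}

\section{A Lower Bound for Long Numbers}\label{sec:lower}

The factor $W^c$ in Theorem~\ref{thm:sched} comes from guessing the totals $p_z,w_z$ and from recording costs as exponents. The following reduction indicates that the size of the numbers does matter. Recall that \textsc{Subset Sum} asks whether some of the positive integers $a_1,\dots,a_N$ add up to a target $t$.

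\begin{theorem}\label{thm:lower}
\textsc{Subset Sum} on $N$ numbers with sum $A$ reduces in polynomial time to \textsc{Weighted Scheduling} on $2N+1$ jobs with $W=O(A^6)$, where the precedence graph is an oriented tree. In particular, if \textsc{Weighted Scheduling} can be solved in time $2^{o(n)}(\log W)^{O(1)}$, then \textsc{Subset Sum} can be solved in time $2^{o(N)}(\log A)^{O(1)}$.
\end{theorem}
\begin{proof}
Assume $0\le t\le A$ and let $M=2A^3$. Create a job $o$ of length $M$ and weight $M^2-2tM$. For each $i$, create a job $u_i$ of length $a_i$ and weight $Ma_i-a_i^2$, and a job $v_i$ of length $0$ and weight $2Ma_i$ that must follow $u_i$ and $o$. All weights are nonnegative.

We may restrict attention to schedules in which $C_{v_i}=\max(C_{u_i},C_o)$. Let $I$ be the set of indices $i$ such that $u_i$ precedes $o$; every set $I$ can occur. Put $x=\sum_{i\in I}a_i$ and $J=\sum_{i\notin I}a_i^2$. The sum $\Gamma=\sum_jp_jC_j$ over all jobs does not depend on the order. Furthermore,
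\[
C_o=x+M,\qquad2\sum_ia_iC_{v_i}=2A(x+M)+(A-x)^2+J,\qquad\sum_ia_i^2C_{u_i}=MJ+\theta
\]
for some $\theta\in[0,A^3]$. The cost of the schedule is therefore
\[
M\Gamma+M\bigl(2(A-t)(x+M)+(A-x)^2\bigr)-\theta=M\Gamma'+M(x-t)^2-\theta,
\]
where $\Gamma'=\Gamma+2(A-t)M+A^2-t^2$. Since $\theta<M$, the cost is at most $M\Gamma'$ if and only if $x=t$.
\end{proof}

\section{Conclusion}\label{sec:conc}

We have shown that \textsc{Minimum Fill-In} can be solved in time $2^{o(n)}$, and that the same holds for \textsc{Weighted Scheduling} with numbers of $o(n)$ bits. Both algorithms rest on the same division of labor. Large connected parts of a solution are cheap to describe, while small parts can be handled by nodes so small that a longer description does no harm. Extending the scheduling result to numbers of $O(n)$ bits would give a subexponential algorithm for \textsc{Subset Sum} with numbers of linear length.

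Our constants are enormous, and the exponent of $W$ in Theorem~\ref{thm:sched} grows as $\eps$ decreases. Theorem~\ref{thm:lower} does not explain this growth, since \textsc{Subset Sum} has a pseudopolynomial algorithm.

\begin{openproblem}
Can \textsc{Weighted Scheduling} be solved in time $2^{o(n)}W^{O(1)}$, with an exponent of $W$ that is an absolute constant?
\end{openproblem}

\end{document}
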